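\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Ex}[Cor]{Example}
\newtheorem{Rem}[Cor]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\Z{{\mathbb Z}} \def\R{{\mathbb R}}
\def\cE{{\mathcal E}} \def\cG{{\mathcal G}} \def\cV{{\mathcal V}}
\def\fp{{\mathfrak p}} \def\e{\varepsilon}
\def\mult{\operatorname{mult}} \def\ord{\operatorname{ord}}
\def\GL{\operatorname{GL}} \def\diag{\operatorname{diag}}
\def\secref#1{\S\ref{#1}}

\begin{document}

\title[Multiplicity estimates and the subspace theorem]{Multiplicity
estimates, differential polynomials and the subspace theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

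\begin{abstract}
  We study the order of vanishing of a polynomial along trajectories of
  a non-linear system of algebraic differential equations. The estimates
  of Nesterenko and Binyamini agree with the lower bound from linear
  algebra up to a multiplicative constant. Replacing this constant by
  $1+\e$ is the analog of passing from Liouville's inequality to the
  theorems of Roth and Schmidt, and was achieved for linear systems by
  the Chudnovskys and Osgood.

  We prove a subspace theorem for arbitrary polynomial systems. The
  estimate with constant $1+\e$ holds outside a family of proper
  subspaces whose Pl\"ucker ratios all solve one algebraic differential
  equation. The statement is uniform over all trajectories, singular or
  divergent, and requires no D-property. In this generality the family
  cannot be replaced by a finite set. We do not decide whether finitely
  many subspaces suffice for a single trajectory, which is Kolchin's
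  problem.
\end{abstract}
\maketitle

\section{Introduction}

Let $R=\C[z,x_1,\ldots,x_n]$ and consider the system
\begin{equation}\label{eq:system}
  \frac{dx_i}{dz}=\frac{P_i(z,x)}{Q(z,x)},\qquad
  P_i,Q\in R,\quad \deg P_i,\deg Q\le\delta,\quad i=1,\ldots,n,
\end{equation}
where $n,\delta\ge1$. By a \emph{trajectory over $z_0\in\C$} we mean a
formal solution $\gamma\in\C[[z-z_0]]^n$ along which $Q$ does not vanish
identically. It may diverge, and it may pass through a singular point.
For $P\in R$ we write $\mult_\gamma P$ for the order of $P(z,\gamma(z))$
at $z_0$.

Fix $F_1,\ldots,F_m\in R$ of degree at most $\delta$, with $m\ge2$. The
basic example is a list of monomials in $x$. We are interested in the
multiplicities of the polynomials
\begin{equation}\label{eq:P}
  P=a_1(z)F_1+\cdots+a_m(z)F_m,\qquad a_i\in\C[z],\quad \deg a_i\le h_i .
\end{equation}
Throughout, the $h_i$ are non-negative integers and $h=\max h_i$.

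\begin{Rem}\label{rem:dirichlet}
  There are more than $\sum h_i$ free coefficients in~\eqref{eq:P}.
  Hence any multiplicities with sum $\sum h_i$ can be imposed along any
  given trajectories, and no upper bound can have a smaller main term.
\end{Rem}

Under the D-property, the estimates of Nesterenko \cite{nes} and
Binyamini \cite{bin} bound the sum of the multiplicities of $P$ at $q$
points of a trajectory by $\beta(h+q)$. The factor $\beta$ has the right
order of growth in $\deg_xP$, but it is larger than
Remark~\ref{rem:dirichlet} suggests. The question of this paper is:
\emph{is $\sum h_i$ the true main term?} For $F=(1,x_1)$ this asks
whether solutions of algebraic differential equations obey Roth's
theorem, a problem raised by Kolchin in 1959 \cite{kol}. For general $m$
it asks for an analog of Schmidt's subspace theorem. For linear systems
such analogs are due to D.~V. and G.~V. Chudnovsky \cite{chud} and to
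Osgood \cite{osg85}. We know of no subspace theorem in the literature
that covers general non-linear systems.

\subsection{A subspace theorem for polynomial vector fields}
\label{sec:results}

In Schmidt's theorem the exceptional solutions lie in finitely many
proper subspaces. In our setting the subspaces move in a family of
finite dimension, in the following sense.

\begin{Def}
  Let $\Phi\in\C[u,u',u'',\ldots]$ be a non-zero differential
  polynomial. A non-zero proper subspace $S\subset\C(z)^m$ is a
  \emph{$\Phi$-subspace} if every ratio of two Pl\"ucker coordinates of
  $S$ (with non-zero denominator) solves $\Phi(u)=0$.
\end{Def}

For a trajectory $\gamma$ and a subspace $S\subset\C(z)^m$ put
\begin{align*}
  e(\gamma)&=1+\mult_\gamma Q+\min_i\mult_\gamma F_i,\\
  \mult_\gamma(F|S)&=\min\Big\{\mult_\gamma\sum b_iF_i :
     b\in S\cap\C[z]^m\Big\}.
\end{align*}
Thus $e(\gamma)=1$ at a non-singular point where some $F_i$ is non-zero.
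Our main result is the following.

\begin{Thm}\label{thm:main}
  For every $0<\e<1$ there exist an integer $C$ and a non-zero
  differential polynomial $\Phi$ of order at most $C$, depending only on
  \eqref{eq:system}, $F$ and $\e$, with the following property. Let
  $\gamma_1,\ldots,\gamma_q$ be trajectories over distinct points, with
  $e(\gamma_j)<\infty$. Let $P$ be as in~\eqref{eq:P}, with
  $a=(a_1,\ldots,a_m)\ne0$. Then either
  \begin{equation}\label{eq:main}
    \sum_{j=1}^q\mult_{\gamma_j}P\le\sum_{i=1}^m h_i+\e h
      +C\sum_{j=1}^q e(\gamma_j),
  \end{equation}
  or $a$ belongs to a $\Phi$-subspace $S$ with
  $\sum_j\mult_{\gamma_j}(F|S)>\e h/2$.

  One can take $C\le(mn/\e)^c(1+\log\delta)^2$, where $c$ is an absolute
  constant.
\end{Thm}

The main term in~\eqref{eq:main} is optimal for every multi-index
$(h_1,\ldots,h_m)$. The number of points is arbitrary, and the
$\gamma_j$ may be unrelated solutions of~\eqref{eq:system}. We assume
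neither the D-property nor any independence of the $F_i$. The constant
$C$ is polynomial in the dimension and polylogarithmic in the degree of
the system. Example~\ref{ex:infinite} shows that the family of
$\Phi$-subspaces cannot be replaced by a finite set, or by a set of
bounded height.

Theorem~\ref{thm:main} is deduced from a parametric subspace theorem
(Theorem~\ref{thm:param}). That result allows $m$ linear forms at every
point and describes all the successive minima. In the original setting
of Kolchin we obtain the following.

\begin{Cor}\label{cor:kolchin}
  Let $f\in\C[[z]]$ satisfy an algebraic differential equation and let
  $0<\e<1$. There exist $C$ and a non-zero differential polynomial
  $\Phi$ such that $\Phi(p/r)=0$ for all non-zero $p,r\in\C[z]$ with
  \begin{equation}
    \ord_0(f-p/r)>\deg p+\deg r+\e\max(\deg p,\deg r)+C.
  \end{equation}
\end{Cor}

Let us be explicit about what is not proved. If $\gamma$ is a fixed
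trajectory along which the $F_i$ are linearly independent over $\C(z)$,
one expects that only finitely many subspaces are needed. This would
solve Kolchin's problem in full. Our result reduces that problem, for
all $m$, to a question about the rational solutions of a single
differential equation (Corollary~\ref{cor:fixed}). We leave that
question open.

\subsection{Synopsis of this paper}

\subsubsection{The method}

The proofs of Roth and Schmidt use an auxiliary polynomial $G$ vanishing
to high order at the target. By the law of large numbers, the vanishing
conditions are a small proportion of the coefficients of $G$. Each
condition must then be expressed over the ground field, which multiplies
their number by the degree of the target. For a transcendental target
this factor grows with $\deg G$, and the classical argument breaks down.

We take $G$ to be a form of degree $d$ in the \emph{derivatives} of the
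unknown vector. The argument has three steps.
\begin{enumerate}
\item The proportion of conditions decays exponentially in $d$. The
  derivatives of the target lie in a field of finite transcendence
  degree, so expressing a condition over $\C$ costs only a factor
  polynomial in $d$. Hence the admissible forms $G$ fill almost the
  whole space, and they work for all trajectories at once.
\item The polynomials $P$ with prescribed multiplicities form a lattice
  over $\C[z]$. We substitute a reduced basis of this lattice into $G$.
  A comparison of degrees and orders shows that a gap between two
  successive minima forces many coefficients to vanish.
\item Suppose that the subspace below the gap could be deformed by an
  arbitrary function. A torus action degenerates this deformation to an
  elementary one, and the latter is incompatible with the abundance of
  admissible forms.
\end{enumerate}
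The third step takes the place of Roth's lemma. It is responsible for
the finite dimension of the exceptional family, and we regard it as the
main new ingredient.

Auxiliary differential polynomials were introduced into this subject by
Kolchin \cite{kol} and developed by Osgood \cite{osg77} and Schmidt
\cite{sch79}. For $m=2$ our first step is close in spirit to their
program, and we claim no priority for the idea of counting such
polynomials. Combining the law of large numbers with the filtration by
successive minima is modeled on Faltings and W\"ustholz \cite{fw}.

\subsubsection{Organization of this paper}

In~\secref{sec:prelim} we introduce lattices and jets and state the
parametric theorem. In~\secref{sec:aux} we carry out the first two
steps, and in~\secref{sec:key} the third. In~\secref{sec:estimates} we
derive the multiplicity estimates. Some remarks are collected
in~\secref{sec:conclusion}, and the appendix reviews earlier work.

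\section{Lattices and jets}
\label{sec:prelim}

Let $L$ be an $m\times m$ matrix over $R$, with entries of degree at
most $\delta$ and $\det L\ne0$. Put
\begin{equation}
  \Theta=Q\det L,\qquad e_L(\gamma)=1+\mult_\gamma\Theta .
\end{equation}
The system~\eqref{eq:system} defines a derivation of $R[1/\Theta]$. If
$e_L(\gamma)<\infty$, then restriction to $\gamma$ is a homomorphism of
differential rings into $\C((z-z_0))$.

\subsection{The lattice of a vanishing problem}

A \emph{vanishing problem} consists of trajectories
$\gamma_1,\ldots,\gamma_q$ ($q\ge1$) over distinct points
$z_1,\ldots,z_q$ with $e_L(\gamma_j)<\infty$, together with non-negative
integers $T_{j,i}$ and $h_i$, where $1\le j\le q$ and $1\le i\le m$. We
set
\begin{equation}
  T=\sum_{j,i}T_{j,i},\qquad H=T+\sum_i h_i,\qquad
  E=\sum_j e_L(\gamma_j),
\end{equation}
and define the $\C[z]$-module
\begin{equation}
  \cE=\{a\in\C[z]^m:\ \mult_{\gamma_j}(La)_i\ge T_{j,i}
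       \text{ for all }j,i\}.
\end{equation}
Let $\|a\|=\max_i(\deg a_i-h_i)$. The $l$-th \emph{successive minimum}
$\lambda_l$ is the least $\lambda$ such that $\cE$ contains $l$ linearly
independent vectors with $\|a\|\le\lambda$. By the theory of reduced
bases \cite{mah41}, $\cE$ has a basis $A_1,\ldots,A_m$ with
$\|A_l\|=\lambda_l$, and the matrix $A$ with these columns satisfies
\begin{equation}
  \sum_l\lambda_l+\sum_i h_i=\deg\det A=\dim_\C\C[z]^m/\cE .
\end{equation}
We denote by $S_s$ the span of $A_1,\ldots,A_s$ over $\C(z)$.

\begin{Lem}\label{lem:minima}
  We have $|\lambda_l|\le H$ for every $l$, and
  \begin{equation}\label{eq:sum-minima}
    T-E-\sum h_i\le\sum\lambda_l\le T-\sum h_i .
  \end{equation}
\end{Lem}
\begin{proof}
  A non-zero polynomial vector has $\|a\|\ge-h$. Also, $\cE$ contains
  each coordinate vector multiplied by
  $\prod_j(z-z_j)^{\max_iT_{j,i}}$, so $\lambda_m\le T$.

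  The module $\cE$ is the kernel of the map induced by $L$ from
  $\C[z]^m$ to $\bigoplus_{j,i}\C[[z-z_j]]/(z-z_j)^{T_{j,i}}$. The
  target has dimension $T$. By the Chinese remainder theorem the
  cokernel has dimension at most $\sum_j\mult_{\gamma_j}\det L\le E$.
\end{proof}

\begin{Thm}\label{thm:param}
  For every $0<\e<1$ there exist an integer
  $C_0\le(mn/\e)^c(1+\log\delta)^2$, with $c$ an absolute constant, and
  a non-zero differential polynomial $\Phi$ of order at most $C_0$, with
  the following property. For every vanishing problem and every
  $1\le s<m$, if
  \begin{equation}\label{eq:gap}
    \lambda_{s+1}-\lambda_s>\e H+C_0E
  \end{equation}
  then $S_s$ is a $\Phi$-subspace.
\end{Thm}

\subsection{Forms on the space of jets}

Fix $0<\eta\le1/(2m)$ and a positive integer $d$, and put $k=d^2$. For a
commutative $\C$-algebra $B$ write $J(B)=B[t]/(t^{k+1})$. If $B$ is a
differential ring and $M$ is a matrix over $B$, its \emph{jet} is
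\begin{equation}
  jM=\sum_{r=0}^kM^{(r)}\frac{t^r}{r!} .
\end{equation}
The Leibniz rule says that $j(MM')=jM\cdot jM'$.

Let $y$ be the column vector with entries $y_i=\sum_{r=0}^ky_{i,r}t^r$,
$i=1,\ldots,m$, where the $y_{i,r}$ are independent variables. Let $W$
be the space of complex forms of degree $d$ in the $y_{i,r}$. For
$G\in W\otimes B$ and an $m\times m$ matrix $g$ over $J(B)$, define
$G[g]\in W\otimes B$ by
\begin{equation}
  G[g](y)=G(gy),\qquad\text{so that}\qquad G[gg']=G[g][g'].
\end{equation}

The \emph{type} of a monomial is $\nu=(\nu_1,\ldots,\nu_m)$, where
$\nu_i$ is its total degree in $y_{i,0},\ldots,y_{i,k}$. A type, or a
monomial of that type, is \emph{balanced} if $|\nu_i-d/m|\le\eta d$ for
all $i$. A form is balanced if all its monomials are.

\begin{Lem}\label{lem:count}
  The number of unbalanced monomials is at most $\theta\dim W$, where
  $\theta=4me^{-2\eta^2d}$.
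\end{Lem}
\begin{proof}
  The number of monomials of type $\nu$ is
  \begin{equation}
    \prod_i\binom{k+\nu_i}{\nu_i}
    =\frac{(k+1)^d}{\nu_1!\cdots\nu_m!}
     \prod_i\prod_{r=0}^{\nu_i-1}\Big(1+\frac r{k+1}\Big).
  \end{equation}
  The double product lies between $1$ and $\exp(d^2/2k)<2$. Hence the
  proportion of unbalanced monomials is at most twice the probability
  that a multinomial vector, with $d$ trials and $m$ equally likely
  outcomes, is unbalanced. By Hoeffding's inequality \cite{hoe} this
  probability is at most $2me^{-2\eta^2d}$.
\end{proof}

\begin{Def}\label{def:V}
  Let $1\le s<m$. For a type $\nu$ and indices $\beta\le s<\alpha$, let
  $\nu^{\alpha\to\beta}$ be the type obtained by replacing
  $(\nu_\beta,\nu_\alpha)$ with $(\nu_\beta+\nu_\alpha,0)$. Let $\cV_s$
  be the smallest set of types which
  \begin{enumerate}
  \item contains $\nu^{\alpha\to\beta}$ for all balanced $\nu$ and all
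    $\beta\le s<\alpha$;
  \item is closed under moving one unit from any coordinate to a
    coordinate of smaller index.
  \end{enumerate}
  Let $W_s^+\subset W$ be the span of the monomials whose type is not in
  $\cV_s$.
\end{Def}

An upper triangular matrix $g$ over $J(B)$ replaces $y_i$ by a
combination of the $y_l$ with $l\ge i$. By condition~(2), the map
$G\mapsto G[g]$ therefore preserves $W^+_s\otimes B$.

\section{The auxiliary forms}
\label{sec:aux}

Put $N=(2k+1)d(m+1)\delta$. From now on $d$ is the least positive
integer such that
\begin{equation}\label{eq:choice-d}
  2\theta\,(N+1)^{n+1}<1 .
\end{equation}
Since $\theta$ decays exponentially in $d$ while $N$ grows polynomially,
such an integer exists, and
\begin{equation}\label{eq:size-d}
  d=O\big(\eta^{-2}n\log(mn\delta/\eta)\big).
\end{equation}

\begin{Def}
  Let $\cG\subset W$ be the complex vector space of forms $G$ such that
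  both $G$ and $G[jL^{-1}]\in W\otimes R[1/\Theta]$ are balanced.
\end{Def}

\begin{Prop}\label{prop:many}
  For $G\in W$, the coefficients of $\Theta^{(2k+1)d}\,G[jL^{-1}]$ are
  polynomials in $R$ of degree at most $N$. Moreover,
  $\dim\cG>\theta\dim W$.
\end{Prop}
\begin{proof}
  Let $\xi=Q\partial_z+\sum P_i\partial_{x_i}$ and
  $\delta_1=(m+1)\delta$, so that $\deg\Theta\le\delta_1$. Each entry of
  $L^{-1}$ has the form $U/\Theta$ with $U\in R$ and
  $\deg U\le\delta_1$. We have
  \begin{equation}
    \Big(\frac U{\Theta^r}\Big)'
    =\frac{\det L\cdot(\Theta\,\xi U-rU\,\xi\Theta)}{\Theta^{r+2}},
  \end{equation}
  and the numerator has degree at most $\deg U+2\delta_1$. By induction,
  the coefficients of $\Theta^{2k+1}jL^{-1}$ are polynomials of degree
  at most $(2k+1)\delta_1$. The first assertion follows because $G$ has
  degree $d$.

  Consequently, the vanishing of one coefficient of $G[jL^{-1}]$ amounts
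  to at most $(N+1)^{n+1}$ linear equations over $\C$. By
  Lemma~\ref{lem:count} and~\eqref{eq:choice-d},
  \begin{equation*}
    \dim\cG\ge\big(1-\theta-\theta(N+1)^{n+1}\big)\dim W>\theta\dim W.
    \qedhere
  \end{equation*}
\end{proof}

The space $\cG$ does not depend on a vanishing problem. We now evaluate
its elements on a reduced basis.

\begin{Prop}\label{prop:vanish}
  Consider a vanishing problem with reduced basis $A$, and suppose that
  \begin{equation}\label{eq:gap-eta}
    \lambda_{s+1}-\lambda_s>2m(m+1)\eta H+2m(2k+1)E .
  \end{equation}
  Then $G[jA]\in W_s^+\otimes\C[z]$ for every $G\in\cG$.
\end{Prop}
\begin{proof}
  Let $\phi\in\C[z]$ be a non-zero coefficient of $G[jA]$, belonging to
  a monomial of type $\mu$. Write $\mu\cdot\lambda=\sum\mu_l\lambda_l$.

  The entry $A_{il}$ and all its derivatives have degree at most
  $h_i+\lambda_l$. Since $G$ is balanced and $h_i\ge0$,
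  \begin{equation}\label{eq:deg}
    \deg\phi\le\mu\cdot\lambda+\Big(\frac1m+\eta\Big)d\sum_ih_i .
  \end{equation}
  Along $\gamma_j$ we use the identity $G[jA]=G[jL^{-1}][j(LA)]$. The
  form $G[jL^{-1}]$ is balanced. By Proposition~\ref{prop:many} its
  coefficients have order at least $-(2k+1)d\mult_{\gamma_j}\Theta$. The
  coefficients in the $i$-th row of $j(LA)$ have order at least
  $T_{j,i}-k$. Therefore
  \begin{equation}\label{eq:ord}
    \ord_{z_j}\phi\ge\Big(\frac1m-\eta\Big)d\sum_iT_{j,i}
       -(2k+1)d\,e_L(\gamma_j).
  \end{equation}
  The points $z_j$ are distinct, so $\sum_j\ord_{z_j}\phi\le\deg\phi$.
  Together with~\eqref{eq:sum-minima}, this gives
  \begin{equation}\label{eq:weight-lower}
    \mu\cdot\lambda\ge\frac dm\sum_l\lambda_l-\eta dH-(2k+1)dE .
  \end{equation}

  Now let $\nu$ be balanced and $\beta\le s<\alpha$. Then
  $\nu_\alpha\ge d/(2m)$, and $|\lambda_l|\le H$ by
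  Lemma~\ref{lem:minima}. Hence
  \begin{equation}\label{eq:weight-upper}
    \nu^{\alpha\to\beta}\cdot\lambda
    =\nu\cdot\lambda-\nu_\alpha(\lambda_\alpha-\lambda_\beta)
    \le\frac dm\sum_l\lambda_l+\eta dmH
       -\frac d{2m}(\lambda_{s+1}-\lambda_s).
  \end{equation}
  Moving a unit to a smaller index does not increase the product with
  $\lambda$. So the same upper bound holds for every type in $\cV_s$.
  By~\eqref{eq:gap-eta} it is smaller than the right hand side
  of~\eqref{eq:weight-lower}. Thus $\mu\notin\cV_s$.
\end{proof}

\section{The key lemma}
\label{sec:key}

The conclusion of Proposition~\ref{prop:vanish} is a system of
differential equations for $A$, with constant coefficients, which
depends only on $s$. We show that it confines the span of the first $s$
columns to a family of finite dimension. The only property of $\cG$
that we use is its dimension.

\begin{Lem}\label{lem:key}
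  Let $K\supset\C$ be a differential field whose derivation vanishes on
  $\C$. Let $A\in\GL_m(K)$ satisfy
  \begin{equation}\label{eq:key-hyp}
    G[jA]\in W_s^+\otimes K\qquad\text{for all }G\in\cG.
  \end{equation}
  Then the Pl\"ucker ratios of the span of the first $s$ columns of $A$,
  together with all their derivatives, generate a field of transcendence
  degree at most $ks(m-s)$ over $\C$.
\end{Lem}
\begin{proof}
  Let $\Omega$ be the $K$-vector space of K\"ahler differentials of $K$
  over $\C$. The derivation of $K$ induces an additive operator $D$ on
  $\Omega$, given by $D(f\,\mathrm dg)=f'\,\mathrm dg+f\,\mathrm d(g')$.
  Let $U=A^{-1}\mathrm dA$, a matrix with entries in $\Omega$.

  \begin{Claim}
    For $\beta\le s<\alpha$, the differentials
    $U_{\alpha\beta},DU_{\alpha\beta},\ldots,D^kU_{\alpha\beta}$ are
    linearly dependent over $K$.
  \end{Claim}

  Let us first deduce the lemma. By the claim, each $U_{\alpha\beta}$
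  with $\beta\le s<\alpha$ lies in a $D$-stable subspace of dimension at
  most $k$. The sum $\Omega_0$ of these subspaces has dimension at most
  $ks(m-s)$. Let $\omega=A_1\wedge\cdots\wedge A_s$. Since
  $\mathrm dA=AU$,
  \begin{equation}
    \mathrm d\omega=\Big(\sum_{\beta\le s}U_{\beta\beta}\Big)\omega
     +\sum_{\beta\le s<\alpha}U_{\alpha\beta}\,\omega_{\alpha\beta},
  \end{equation}
  where $\omega_{\alpha\beta}$ is obtained from $\omega$ by replacing
  $A_\beta$ with $A_\alpha$. The first term does not contribute to the
  differential of a ratio $\varphi$ of two coordinates of $\omega$.
  Hence $\mathrm d\varphi\in\Omega_0$, and
  $\mathrm d(\varphi^{(r)})=D^r\mathrm d\varphi\in\Omega_0$ for all $r$.
  In characteristic zero, algebraically independent elements have
  linearly independent differentials. The lemma follows.

  We now prove the claim. Suppose that it fails for some
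  $\beta\le s<\alpha$.

  \emph{Step 1: a balanced form.} The map $G\mapsto G[jA]$ is an
  automorphism of $W\otimes K$. So the image of $\cG\otimes K$ has
  dimension greater than $\theta\dim W$, by
  Proposition~\ref{prop:many}. By Lemma~\ref{lem:count} this image
  contains a non-zero balanced form $G_1$. Define weights
  \begin{equation}
    w_\beta=0,\qquad w_\alpha=2,\qquad w_i=1\quad(i\ne\alpha,\beta),
  \end{equation}
  and give a monomial of type $\nu$ the weight $\sum w_i\nu_i$. Let
  $G_0$ be the part of $G_1$ of lowest weight. It is non-zero and
  balanced.

  \emph{Step 2: deformation.} Let $\psi\in J(K)$ be arbitrary. The
  linear functionals on $\Omega$ are the $\C$-derivations
  $\partial\colon K\to K$. By the Leibniz rule for $D$,
  \begin{equation}
    U^\partial:=(jA)^{-1}\,\partial(jA)
    =\sum_{r=0}^k\langle\partial,D^rU\rangle\frac{t^r}{r!},
  \end{equation}
  where $\partial$ acts on the coefficients of $jA$. Since the claim
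  fails, we can choose $\partial$ so that
  $U^\partial_{\alpha\beta}=\psi$.

  Let $\sigma$ be a new variable. The map
  $\exp(\sigma^2\partial)\colon K\to K[[\sigma]]$ is a ring homomorphism
  fixing $\C$. Put
  \begin{equation}
    g=(jA)^{-1}\exp(\sigma^2\partial)(jA)=1+\sigma^2U^\partial+O(\sigma^4).
  \end{equation}
  The conditions~\eqref{eq:key-hyp} are polynomial equations over $\C$
  in the coefficients of $jA$. They are therefore also satisfied by
  $\exp(\sigma^2\partial)(jA)=jA\cdot g$. By linearity,
  $G_1[g]\in W_s^+\otimes K[[\sigma]]$.

  Since $g\equiv1\bmod\sigma^2$, we can factor $g=g_-g_+$ over
  $J(K[[\sigma]])$, with $g_-$ lower unipotent, $g_+$ upper triangular,
  and both congruent to $1$ modulo $\sigma^2$. Below the diagonal, $g_-$
  agrees with $\sigma^2U^\partial$ modulo $\sigma^4$. Upper triangular
  matrices preserve $W_s^+$, so
  \begin{equation}\label{eq:lower}
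    G_1[g_-]=G_1[g][g_+^{-1}]\in W_s^+\otimes K[[\sigma]].
  \end{equation}

  \emph{Step 3: degeneration.} Let
  $\tau=\diag(\sigma^{w_1},\ldots,\sigma^{w_m})$. For $i>l$, the $(i,l)$
  entry of $\tau^{-1}g_-\tau$ is divisible by $\sigma^{2+w_l-w_i}$. This
  exponent is positive unless $(i,l)=(\alpha,\beta)$, in which case it
  is zero. Hence
  \begin{equation}
    \tau^{-1}g_-\tau=1+\psi I_{\alpha\beta}+O(\sigma),
  \end{equation}
  where $I_{\alpha\beta}$ is the matrix unit. Also
  $G_1[\tau]=\sigma^w(G_0+O(\sigma))$, where $w$ is the weight of $G_0$.
  By~\eqref{eq:lower},
  \begin{equation}
    G_1[\tau][\tau^{-1}g_-\tau]=G_1[g_-][\tau]\in W_s^+\otimes K[[\sigma]].
  \end{equation}
  Dividing by $\sigma^w$ and setting $\sigma=0$, we obtain
  \begin{equation}\label{eq:elementary}
    G_0[1+\psi I_{\alpha\beta}]\in W_s^+\otimes K
    \qquad\text{for every }\psi\in J(K).
  \end{equation}

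  \emph{Step 4: contradiction.} Let $\nu$ be the type of a monomial of
  $G_0$. Let $G_\nu\ne0$ be the sum of the terms of $G_0$ whose type
  agrees with $\nu$ outside the positions $\alpha,\beta$. The
  substitution in~\eqref{eq:elementary} is
  $y_\alpha\mapsto y_\alpha+\psi y_\beta$. The terms of type
  $\nu^{\alpha\to\beta}$ in the result are obtained by putting
  $y_\alpha=\psi y_\beta$ in $G_\nu$. Since $\nu$ is balanced,
  $\nu^{\alpha\to\beta}\in\cV_s$, and these terms vanish. Thus $G_\nu$
  vanishes whenever $y_\alpha=\psi y_\beta$ for some $\psi\in J(K)$.

  Every $y\in J(K)^m$ with $y_{\beta,0}\ne0$ satisfies such a relation,
  because $y_\beta$ is then a unit. These points are Zariski dense, so
  $G_\nu=0$. This contradiction proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
  Take $\eta=\e/(2m(m+1))$, choose $d$ by~\eqref{eq:choice-d}, and put
  $C_0=m^2(2k+1)$. The bound on $C_0$ follows from~\eqref{eq:size-d}.
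  Since $m\ge2$, condition~\eqref{eq:gap} implies~\eqref{eq:gap-eta}.

  Fix $s$. Consider the ring of differential polynomials over $\C$ in
  the entries of a generic $m\times m$ matrix $\mathbf A$. By the
  Ritt--Raudenbush theorem \cite{ritt}, the radical differential ideal
  generated by the equations~\eqref{eq:key-hyp} is a finite intersection
  of prime differential ideals. Let $\fp$ be one of them, with
  $\det\mathbf A\notin\fp$. Let $\omega_1,\omega_2$ be two maximal
  minors of the first $s$ columns of $\mathbf A$, with
  $\omega_2\notin\fp$.

  Apply Lemma~\ref{lem:key} to the fraction field of the quotient by
  $\fp$. We obtain a non-zero differential polynomial over $\C$, of
  order at most $ks(m-s)\le C_0$, which vanishes at $\omega_1/\omega_2$
  in this field. It then vanishes at $\omega_1/\omega_2$ for every zero
  of $\fp$ with $\omega_2\ne0$. Let $\Phi$ be the product of these
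  polynomials over the finitely many choices of
  $s,\fp,\omega_1,\omega_2$.

  If a vanishing problem satisfies~\eqref{eq:gap}, then by
  Proposition~\ref{prop:vanish} its reduced basis is an invertible zero
  of one of the ideals $\fp$. Hence $S_s$ is a $\Phi$-subspace.
\end{proof}

\section{The multiplicity estimates}
\label{sec:estimates}

\subsection{From a small vector to a gap}

Given $0<\e<1$, apply Theorem~\ref{thm:param} with $\e'=\e/(8m^3)$. Let
$C_0$ and $\Phi$ be the result, and put $C=8m^2C_0$.

\begin{Lem}\label{lem:select}
  Consider a vanishing problem, and put $X=\e h+CE$. Suppose that
  $T=\sum h_i+\lfloor X\rfloor+1$, and that $\cE$ contains a vector
  $a\ne0$ with $\|a\|\le0$. Then for some $s<m$ the space $S_s$ is a
  $\Phi$-subspace containing $a$, and
  $\lambda_1+\cdots+\lambda_s\le X/2$.
\end{Lem}
\begin{proof}
  Let $\rho=\e'H+C_0E$. Since $H\le2mh+2X$, we have
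  \begin{equation}
    \rho\le\frac X{4m^2}+\frac X{8m^2}+\frac X{8m^2}=\frac X{2m^2}.
  \end{equation}
  Let $s_0\ge1$ be the last index with $\lambda_{s_0}\le0$. Then
  $a\in S_{s_0}$. Let $s\ge s_0$ be the first index such that either
  $s=m$ or $\lambda_{s+1}-\lambda_s>\rho$. Then $\lambda_s\le m\rho$, so
  $\lambda_1+\cdots+\lambda_s\le m^2\rho\le X/2$.

  By~\eqref{eq:sum-minima}, the sum of all the minima exceeds
  $X-E\ge X/2$. Hence $s<m$, and Theorem~\ref{thm:param} applies.
\end{proof}

This gives the subspace theorem in its classical product form.

\begin{Cor}\label{cor:product}
  Let $\gamma_1,\ldots,\gamma_q$ be trajectories over distinct points,
  with $e_L(\gamma_j)<\infty$. Every non-zero $a\in\C[z]^m$ with
  $\deg a_i\le h_i$ either lies in a $\Phi$-subspace or satisfies
  \begin{equation}
    \sum_{j=1}^q\sum_{i=1}^m\mult_{\gamma_j}(La)_i
    \le\sum_{i=1}^m h_i+\e h+C\sum_{j=1}^qe_L(\gamma_j).
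  \end{equation}
\end{Cor}
\begin{proof}
  If the inequality fails, choose integers
  $0\le T_{j,i}\le\mult_{\gamma_j}(La)_i$ with the sum required in
  Lemma~\ref{lem:select}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Enlarge~\eqref{eq:system} by $m(m-1)$ new variables with derivative
  zero. Let $L$ have first row $(F_1,\ldots,F_m)$, and let the new
  variables be its remaining entries. Take $C$ and $\Phi$ as above for
  the enlarged system. The bound on $C$ follows from the bound on $C_0$,
  after increasing $c$.

  For each $\gamma_j$ choose an index $i_0$ minimizing
  $\mult_{\gamma_j}F_i$. Extend $\gamma_j$ by taking the last $m-1$ rows
  of $L$ to be the coordinate vectors with indices other than $i_0$.
  Then $\det L=\pm F_{i_0}$ along $\gamma_j$, so
  $e_L(\gamma_j)=e(\gamma_j)$.

  Suppose that~\eqref{eq:main} fails. Put $T_{j,i}=0$ for $i>1$, and
  choose $0\le T_{j,1}\le\mult_{\gamma_j}P$ with the sum required in
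  Lemma~\ref{lem:select}. We obtain a $\Phi$-subspace $S=S_s$ containing
  $a$.

  It remains to estimate $\mult_{\gamma_j}(F|S)$. Let $B$ be an
  $m\times s$ matrix whose columns form a basis of $S\cap\C[z]^m$, and
  write $(A_1,\ldots,A_s)=BM$ with $M$ an $s\times s$ polynomial matrix.
  The polynomial $\det M$ divides every maximal minor of
  $(A_1,\ldots,A_s)$. Hence
  \begin{equation}
    \deg\det M\le\sum h_i+\lambda_1+\cdots+\lambda_s\le\sum h_i+X/2 .
  \end{equation}
  The row $FB=F\,(A_1,\ldots,A_s)M^{-1}$ has order at least
  $T_{j,1}-\ord_{z_j}\det M$ along $\gamma_j$. Therefore
  \begin{equation*}
    \sum_j\mult_{\gamma_j}(F|S)\ge T-\deg\det M>X/2\ge\e h/2. \qedhere
  \end{equation*}
\end{proof}

\subsection{Special cases}

\subsubsection{Newton polytopes}

Fix a finite set $\Sigma\subset\Z^n_{\ge0}$ containing the origin and at
least one other point. Take the $F_i$ to be the monomials $x^\kappa$,
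$\kappa\in\Sigma$, increasing $\delta$ if necessary. Let
$\Delta\subset\R_{\ge0}\times\R_{\ge0}^n$ be a polytope which is stable
under decreasing the first coordinate and whose integer points project
onto $\Sigma$. Let $d_z$ be the largest first coordinate on $\Delta$.

Theorem~\ref{thm:main} shows that, outside the $\Phi$-subspaces, a
polynomial $P$ with Newton polytope contained in $\Delta$ satisfies
\begin{equation}
  \sum_{j=1}^q\mult_{\gamma_j}P\le\#(\Delta\cap\Z^{n+1})+\e d_z+Cq
\end{equation}
at any non-singular points over distinct values of $z$. So the volume
bounds of \cite{bin} are replaced by the number of lattice points, with
coefficient one. The price is the exceptional family, and the dependence
of $C$ and $\Phi$ on $\Sigma$.

\subsubsection{Rational approximation}

\begin{proof}[Proof of Corollary~\ref{cor:kolchin}]
  Choose an equation $\Psi(z,f,\ldots,f^{(l)})=0$ of minimal order $l$,
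  and of minimal degree in $f^{(l)}$. Its partial derivative $Q$ with
  respect to $f^{(l)}$ does not vanish at $f$. Differentiating the
  equation shows that $(f,\ldots,f^{(l)})$ is a trajectory of a
  system~\eqref{eq:system} with denominator $Q$.

  Apply Theorem~\ref{thm:main} with $F=(1,-x_1)$, $a=(p,r)$,
  $h_1=\deg p$ and $h_2=\deg r$. We have
  $\ord_0(p-rf)\ge\ord_0(f-p/r)$. A $\Phi$-subspace containing $a$ is
  the line spanned by $a$, and $p/r$ is one of its Pl\"ucker ratios.
\end{proof}

\subsubsection{A single trajectory}

\begin{Cor}\label{cor:fixed}
  Let $\gamma$ be a trajectory along which $F_1,\ldots,F_m$ are linearly
  independent over $\C(z)$. Then at least one of the following holds.
  \begin{enumerate}
  \item For some $C_\gamma$, every non-zero $P$ as in~\eqref{eq:P}
    satisfies $\mult_\gamma P\le\sum h_i+\e h+C_\gamma$.
  \item There is a sequence of distinct $\Phi$-subspaces $S$, each
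    containing a vector that violates~\eqref{eq:main}, along which
    $\mult_\gamma(F|S)\to\infty$.
  \end{enumerate}
\end{Cor}
\begin{proof}
  For bounded $h$ the multiplicities are bounded, since the series
  $P|_\gamma$ are non-zero and lie in a space of finite dimension. So if
  (1) fails, then~\eqref{eq:main} fails for arbitrarily large $h$. The
  subspaces given by Theorem~\ref{thm:main} satisfy
  $\e h/2<\mult_\gamma(F|S)<\infty$. Hence each of them occurs for only
  finitely many $h$.
\end{proof}

\subsection{The exceptional family is necessary}

\begin{Ex}\label{ex:infinite}
  Consider the system
  \begin{equation}
    zx_1'=x_3x_1,\qquad zx_2'=(x_4+z)x_2,\qquad x_3'=x_4'=0,
  \end{equation}
  with $Q=z$ and $F=(1,x_1+x_2)$. For positive integers $l$ and $l'$ it
  has the trajectory $\gamma=(z^l,z^{l'}e^z,l,l')$ over the origin. We
  have $e(\gamma)=2$, and $F_1,F_2$ are linearly independent over
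  $\C(z)$ along $\gamma$.

  The polynomial $P=F_2-z^lF_1$ has multiplicity $l'$. It
  violates~\eqref{eq:main}, with $h_1=l$ and $h_2=0$, as soon as $l'$ is
  large. So every line spanned by a vector $(-z^l,1)$ is exceptional.
  These lines have unbounded height. Their Pl\"ucker ratios all solve
  $zuu''-z(u')^2+uu'=0$.
\end{Ex}

\section{Concluding remarks}
\label{sec:conclusion}

The exceptional family is small in the sense of ordinary algebraic
geometry as well. The rational solutions of $\Phi(u)=0$ of degree at
most $h$ form a set of dimension at most $C$, whatever the value of $h$.
Indeed, the coefficients of the generic member of an irreducible family
of solutions lie in the field generated over $\C(z)$ by that member and
its derivatives, and this field has transcendence degree at most $C$.
Hence the $\Phi$-subspaces of height at most $h$ depend on a number of
parameters that is bounded independently of $h$.

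The coefficients of $P_i$, $Q$ and $F_i$ may be adjoined
to~\eqref{eq:system} as variables with derivative zero. Thus, at the
cost of a larger $C$, the equation $\Phi$ can be chosen to depend only
on $m,n,\delta$ and $\e$.

To finish Kolchin's problem one must exclude the second alternative of
Corollary~\ref{cor:fixed}. The mere existence of the equation $\Phi$ is
not enough for this. For instance, the diagonal Pad\'e approximants of
$e^z$ are quotients of confluent hypergeometric polynomials. They satisfy
a common algebraic differential equation, and they converge to $e^z$. A
proof will have to use the size of the gap a second time.

It would also be interesting to determine the exact constant when
$\deg_xP$ grows together with $\deg_zP$. The constant in
Theorem~\ref{thm:main} is polynomial in $m$, but the exceptional family
changes with the $F_i$, and our argument gives no control over this
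dependence.

\appendix
\section{A review of earlier work}

\subsection{Estimates up to a constant factor}

Multiplicity estimates for linear systems go back to the lemma of
Shidlovskii \cite{shid}, refined by Bertrand and Beukers \cite{bb}. They
have the exact main term when the span of the $F_i$ over $\C(z)$ is
stable under differentiation. For non-linear systems Nesterenko
\cite{nes} obtained the order of growth $\deg_zP\,(\deg_xP)^n$ under the
D-property. Binyamini \cite{bin} gave a proof by local intersection
theory and extended the estimate to Newton polytopes. Binyamini and
Salant \cite{bs} have proved an archimedean counterpart. These
non-linear results rest on the B\'ezout theorem, and they determine the
multiplicity only up to a constant factor.

\subsection{Estimates with the exact constant}

Kolchin \cite{kol} proved a Liouville inequality for solutions of
algebraic differential equations and asked for an improvement in the
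style of Roth. Osgood \cite{osg77} and Schmidt \cite{sch79} studied the
auxiliary differential polynomials that such an improvement calls for.
Schmidt's work led to the Schmidt--Kolchin conjecture on differentially
homogeneous polynomials, proved by Etesse \cite{ete}. We do not need it,
since we work with all forms of a given degree in the jet variables.

The Chudnovskys \cite{chud} and Osgood \cite{osg85} established the
exact main term for solutions of linear equations, with no stability
assumption on their span. An account, with arithmetic applications, is
given by Calegari, Dimitrov and Tang \cite[\S3.2]{cdt}. The Wronskian
method used for linear equations relies on spaces of functions that have
finite dimension and are stable under the differential Galois group.
Such spaces are not available for a general non-linear system.

Finally, the conclusion of Theorem~\ref{thm:main} resembles the theorem
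of Demailly \cite{dem} that entire curves in a variety of general type
satisfy algebraic differential equations. In both cases auxiliary jet
forms are produced by an asymptotic count. In the present setting,
Lemma~\ref{lem:key} shows in addition that the equations cut out a
family of finite dimension.

\begin{thebibliography}{99}

\bibitem{bb} D.~Bertrand and F.~Beukers, \emph{\'Equations
  diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann.
  Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 181--192.

\bibitem{bin} G.~Binyamini, \emph{Multiplicity estimates, analytic
  cycles and Newton polytopes}, arXiv:1407.1183.

\bibitem{bs} G.~Binyamini and Y.~Salant, \emph{Sharp zero estimates for
  trajectories of polynomial vector fields}, arXiv:2609.24148.

\bibitem{cdt} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The linear
  independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$},
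  arXiv:2408.15403.

\bibitem{chud} D.~V. Chudnovsky and G.~V. Chudnovsky, \emph{Rational
  approximations to solutions of linear differential equations}, Proc.
  Nat. Acad. Sci. U.S.A. \textbf{80} (1983), 5158--5162.

\bibitem{dem} J.-P. Demailly, \emph{Holomorphic Morse inequalities and
  the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7}
  (2011), 1165--1207.

\bibitem{ete} A.~Etesse, \emph{On the Schmidt--Kolchin conjecture on
  differentially homogeneous polynomials. Applications to (twisted) jet
  differentials on projective spaces}, arXiv:2302.02634.

\bibitem{fw} G.~Faltings and G.~W\"ustholz, \emph{Diophantine
  approximations on projective spaces}, Invent. Math. \textbf{116}
  (1994), 109--138.

\bibitem{hoe} W.~Hoeffding, \emph{Probability inequalities for sums of
  bounded random variables}, J. Amer. Statist. Assoc. \textbf{58}
  (1963), 13--30.

\bibitem{kol} E.~R. Kolchin, \emph{Rational approximation to solutions
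  of algebraic differential equations}, Proc. Amer. Math. Soc.
  \textbf{10} (1959), 238--244.

\bibitem{mah41} K.~Mahler, \emph{An analogue to Minkowski's geometry of
  numbers in a field of series}, Ann. of Math. (2) \textbf{42} (1941),
  488--522.

\bibitem{nes} Yu.~V. Nesterenko, \emph{Modular functions and
  transcendence questions}, Sb. Math. \textbf{187} (1996), 1319--1348.

\bibitem{osg77} C.~F. Osgood, \emph{Concerning a possible
  ``Thue--Siegel--Roth theorem'' for algebraic differential equations},
  in: Number Theory and Algebra, Academic Press, 1977.

\bibitem{osg85} C.~F. Osgood, \emph{Sometimes effective
  Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number
  Theory \textbf{21} (1985), 347--389.

\bibitem{ritt} J.~F. Ritt, \emph{Differential Algebra}, Amer. Math. Soc.
  Colloq. Publ. 33, 1950.

\bibitem{sch79} W.~M. Schmidt, \emph{Contributions to Diophantine
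  approximation in fields of series}, Monatsh. Math. \textbf{87} (1979),
  145--165.

\bibitem{shid} A.~B. Shidlovskii, \emph{Transcendental Numbers}, de
  Gruyter, 1989.

\end{thebibliography}

\end{document}
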